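\documentclass{amsart}
\usepackage{amssymb}

\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\sph{\mathbb{S}^{n-1}}
\def\crit{2^\star}
\def\eps{\varepsilon}
\def\En{\mathcal{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{claim}{Claim}[section]


\title[Analyticity and finiteness of energy levels]{Sign-changing solutions to critical equations in dimensions three and four: finiteness of the energy levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed real-analytic manifold of dimension three or four, we prove that the solutions of bounded energy to a critical equation with analytic potential form finitely many connected components. The solutions may change sign and blow up with any number of degenerate bubbles. In particular, the energies of the solutions to the Yamabe equation in $\rr^3$ and $\rr^4$ form a closed discrete set, and there is a sign-changing solution of least energy.
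\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{sec:intro}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq3$ and let $h\in C^\infty(M)$. We consider the solutions of arbitrary sign to
\begin{equation}\label{eq:main}
\Delta_gu+hu=|u|^{\crit-2}u\ \hbox{ in }M,
\end{equation}
where $\Delta_g:=-\hbox{div}_g\nabla$ and $\crit:=\frac{2n}{n-2}$. The choice $h\equiv\frac{n-2}{4(n-1)}R_g$, with $R_g$ the scalar curvature, gives the Yamabe equation. We call $\En(u):=\int|u|^{\crit}$ the energy of $u$. We denote by $\mathcal S_\Lambda\subset C^2(M)$ the set of solutions with $\En(u)\leq\Lambda$. By Struwe \cite{Struwe}, a sequence in $\mathcal S_\Lambda$ can lose compactness only by forming finitely many bubbles, that is rescaled solutions to
\begin{equation}\label{eq:rn}
\Delta u=|u|^{\crit-2}u\ \hbox{ in }\rr^n,\qquad u\in D^{1,2}(\rr^n).
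\end{equation}
Positive bubbles are explicit and nondegenerate. The compactness theorems of Li--Zhu \cite{LZ}, Druet \cite{Druet} and Khuri--Marques--Schoen \cite{KMS} rest on these two facts.

\medskip\noindent Neither fact is available for sign-changing bubbles. Many have been constructed, starting with Ding \cite{Ding} and del Pino--Musso--Pacard--Pistoia \cite{DMPP}, but there is no classification. Nondegeneracy, which Duyckaerts--Kenig--Merle \cite{DKM} need in their study of the critical wave equation, has been proved for particular families: see Musso--Wei \cite{MW}, Neves--Pistoia \cite{NP} and Liu--Sun \cite{LS}. Concerning the energies, Weth \cite{Weth} found a gap above twice the energy of the positive bubble, and Clapp--Pistoia--Weth \cite{CPW} bounded the infimum over sign-changing solutions from above. To our knowledge, it was not known in dimensions three and four whether this infimum is attained, or whether the energies can accumulate.

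\medskip\noindent On manifolds, compactness at all energy levels was obtained by V\'etois \cite{Vetois} and Premoselli--V\'etois \cite{PV1} when $n\geq7$, $g$ is locally conformally flat and $h$ satisfies a pointwise inequality. For the Yamabe equation, Premoselli--V\'etois \cite{PV2} treated the lowest level, and Premoselli--Robert \cite{PR} found necessary conditions for blow-up with a single sign-changing bubble. Robert--V\'etois \cite{RV} showed that analyticity can replace nondegeneracy when one standard bubble is glued to a positive minimizer. Here we use analyticity for arbitrary configurations of arbitrary bubbles. We prove:

\begin{thm}\label{th:main}
Assume that $n\in\{3,4\}$ and that $M$, $g$ and $h$ are real-analytic. Then for every $\Lambda>0$, the set $\mathcal S_\Lambda$ has finitely many connected components, and $\En$ takes finitely many values on $\mathcal S_\Lambda$.
\end{thm}

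\noindent No coercivity, curvature or nondegeneracy condition is imposed. The case of the round sphere reads as follows.

\begin{coro}\label{cor:rn}
Let $n\in\{3,4\}$. Every bounded interval contains only finitely many energies of solutions to \eqref{eq:rn}. In particular, \eqref{eq:rn} has a sign-changing solution whose energy is minimal among all sign-changing solutions.
\end{coro}

\noindent The restriction on $n$ makes the nonlinearity, $u^5$ or $u^3$, analytic. Our proof does not cover $n\geq5$.

\medskip\noindent Near a given solution, the Lyapunov--Schmidt reduction identifies the solution set with an analytic set (see Simon \cite{Simon} and Dancer \cite{Dancer}). This settles compact subsets of $\mathcal S_\Lambda$, so the whole difficulty is blow-up. A blowing-up solution consists of finitely many convergent pieces joined by long cylindrical necks. We reduce the equation to a system in finitely many variables, among which are the lengths $T$ of the necks. Because of resonances, the expansion of this system contains terms $T^qe^{-jT}$, and there is no reason for it to converge. Analytic geometry therefore does not apply. For the related problem of the energy levels of $H$-surfaces and harmonic maps, see Malchiodi--Rupflin--Sharp \cite{MRS} and Rupflin \cite{Rupflin}, where simple bubble trees are treated by explicit expansions.

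\medskip\noindent Our proof has two parts. We first show that the expansion of a neck is of Gevrey type. We then prove a finiteness theorem for systems built from such functions. The link is a dichotomy: along a curve defined by the system, a function is either larger than a power of $e^{-T}$ or smaller than $\exp(-e^{\theta T})$. In the second case it vanishes, since it is bounded and holomorphic in arbitrarily wide strips.

\medskip\noindent Several ingredients come from other subjects. A neck is an infinite-dimensional analogue of the passage near a saddle in Dulac's problem, where the use of the Phragm\'en--Lindel\"of principle is due to Ilyashenko \cite{Il}. Kaiser--Rolin--Speissegger \cite{KRS} obtained finiteness for systems of nonresonant planar passages, and van den Dries--Speissegger \cite{DS} for multisummable Gevrey functions. We count components by maximizing a barrier function as in Khovanskii \cite{Kh}, and we use rationally independent valuations as in Wilkie \cite{Wilkie}.

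\medskip\noindent Section \ref{sec:further} contains two more consequences of Theorem \ref{th:main}. The finiteness theorem is stated in Section \ref{sec:tools}. Necks are analyzed in Section \ref{sec:neck}, and Section \ref{sec:reduc} derives Theorem \ref{th:main} from the finiteness theorem, which is proved in Section \ref{sec:fin}. The corollaries are proved in Section \ref{sec:appl}.

\section{Further results}\label{sec:further}

We say that a solution $u$ is degenerate if $\Delta_g+h-(\crit-1)|u|^{\crit-2}$ has a nontrivial kernel. Blow-up with bounded energy can only occur along a continuum of such solutions:

\begin{coro}\label{cor:blow}
Under the assumptions of Theorem \ref{th:main}, let $(u_k)$ be solutions to \eqref{eq:main} such that $\Vert u_k\Vert_\infty\to\infty$ and $\En(u_k)\to\Lambda<\infty$. Then for $k$ large, $\En(u_k)=\Lambda$, the solution $u_k$ is degenerate, and its component in $\mathcal S_\Lambda$ is noncompact.
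\end{coro}

\noindent By contrast, the blowing-up solutions built in \cite{PV2} for smooth metrics in dimensions $n\geq11$ have energies that increase to their limit. For typical analytic potentials, we get compactness at all levels:

\begin{coro}\label{cor:gen}
Let $(M,g)$ be real-analytic with $n\in\{3,4\}$. Let $\mathcal H$ be a separable Banach space of real-analytic functions, continuously and densely embedded in $C^1(M)$. Then for all $h$ in a residual subset of $\mathcal H$, the set $\mathcal S_\Lambda$ is finite for every $\Lambda>0$.
\end{coro}

\section{Dulac germs, general finiteness theorem and preliminary facts}\label{sec:tools}

\subsection{Dulac germs}

Let $E$ be a bounded holomorphic map from a sector $\{|T|>R,\ |\arg T|<\vartheta\}$, $R\geq1$, to a complex Banach space. We call $E$ a \emph{Dulac map} if there is $A>0$ with the following property. For each integer $D\geq2$, there is a holomorphic map $E_D(x,w)$ on $\{|x|,|w|<D^{-A}\}$ such that $\Vert E_D\Vert\leq A$ and
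\begin{equation}\label{def:dulac}
\Vert E(T)-E_D(e^{-T},Te^{-T})\Vert\leq(D^ATe^{-T})^D
\end{equation}
for all real $T>R$ with $Te^{-T}<D^{-A}$.

The functions $T^qe^{-jT}$ form an asymptotic scale. Hence there is one formal series in $(x,w)$ that agrees with the Taylor series of each $E_D$ in degrees less than $D$. We write $E(\infty)$ for its constant term. By the two-constants theorem on discs of fixed radius centered on the real axis, this series is an asymptotic expansion of $E$ in every half-strip $\{|\hbox{Im}\,T|\leq C\}$. Moreover, $E'$ is a Dulac map. Indeed, the remainder $f$ of order $2D$ has bounded second derivative, so $|f'(T)|\leq C\sup_{[T,T+1]}|f|^{1/2}$.

\medskip\noindent A \emph{Dulac germ} is a real-valued germ at the \emph{base point} $(T,z)=(\infty,\dots,\infty,0)$ of the form
\begin{equation}\label{def:germ}
F(T,z)=\Phi\big(E(T_1),\dots,E(T_m),z\big),\qquad(T,z)\in\rr^m\times\rr^N,
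\end{equation}
where $E$ is some Dulac map with $E(\infty)=0$ and $\Phi$ is holomorphic near the origin. We call $T_1,\dots,T_m$ the \emph{long variables}. Dulac germs form a ring that is stable under differentiation and contains $e^{-T_i}$ and $T_ie^{-T_i}$. A family of germs has a \emph{common domain} if all its members extend holomorphically to one set $\{\hbox{Re}\,T_i>R,\ |\hbox{Im}\,T_i|<r,\ |z_j|<r\}$.

A \emph{box} is a set $B=(R,\infty)^m\times(-r,r)^N$, and it is \emph{small} when $R$ is large and $r$ is small. Given finitely many germs and a small box, these functions are also Dulac germs at each point of $[R,\infty]^m\times[-r,r]^N$, the finite $T_i$ being then counted among the variables $z$.

\subsection{General finiteness theorem}

\begin{thm}\label{th:fin}
Let $Z$ be the set of common zeros, in a small box, of a family of Dulac germs with a common domain. If $a_k\in Z$ tends to the base point, then one connected component of $Z$ contains $a_k$ for infinitely many $k$.
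\end{thm}

\subsection{Preliminary facts}

We use the following classical results.
\begin{itemize}
\item Nearby points of a real-analytic set are joined in it by short piecewise analytic arcs. A one-dimensional semianalytic germ is a finite union of analytically parametrized half-branches (\L ojasiewicz \cite{Loj}).
\item If $K$ is a field of characteristic zero and $I$ is a prime ideal of $K[[u_1,\dots,u_q]]$, the matrix $(\partial f/\partial u_i)_{f\in I,\,i\leq q}$ has rank $\hbox{ht}\,I$ modulo $I$ (Nagata's criterion, see \cite[Section 30]{Mat}).
\item Let a field carry a real valuation that is trivial on a subfield $K$ of characteristic zero. Then it embeds as a valued field in a field of Hahn series $\mathbf k((\mathbf t^\rr))$, with $K$ mapped into $\mathbf k$ (Kaplansky \cite{Kap}).
\item A bounded holomorphic function on $\{\hbox{Re}\,\tau>\tau_0,\ |\hbox{Im}\,\tau|<\rho\}$ that is $O(\exp(-e^{\theta\tau}))$ on the real axis vanishes if $2\rho\theta>\pi$ (Phragm\'en--Lindel\"of).
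\end{itemize}
We also need a uniform way to make maxima nondegenerate.

\begin{lem}\label{lem:max}
Let $\Sigma_k$ be nonempty compact sets. Let $f_k:\Sigma_k\to\rr$ and $\pi:\Sigma_k\to\rr^\nu$ be continuous, with $|\pi|\leq1$. Then there is $\ell\in\rr^\nu$, $|\ell|\leq1$, such that for infinitely many $k$, some $c_k\in\Sigma_k$ satisfies
\begin{equation}\label{eq:max}
f_k+\ell\cdot\pi\leq(f_k+\ell\cdot\pi)(c_k)-\tfrac14|\pi-\pi(c_k)|^2\ \hbox{ on }\Sigma_k.
\end{equation}
\end{lem}

\begin{proof}
For $|y|\leq\frac12$, let $c$ maximize $f_k+y\cdot\pi+\frac14|\pi|^2$. Then \eqref{eq:max} holds with $c_k=c$ and $\ell=y+\frac12\pi(c)$. Adding two such inequalities gives $\frac12|\pi(c)-\pi(c')|\leq|\ell-\ell'|$, hence $|y-y'|\leq2|\ell-\ell'|$. So the closed set of admissible $\ell$ has measure bounded below independently of $k$. Some $\ell$ then belongs to infinitely many of these sets.
\end{proof}

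\section{Necks and analyticity}\label{sec:neck}

We fix an analytic chart of $M$ in which $g(0)=\hbox{Id}$. For small $\xi$ and $\mu$, we set
\begin{equation}\label{def:chart}
\chi_{\xi,\mu}(y):=\xi+\mu\,g(\xi)^{-1/2}y,\qquad v(t,\omega):=(\mu e^{-t})^{\frac{n-2}2}u\big(\chi_{\xi,\mu}(e^{-t}\omega)\big).
\end{equation}
On the cylinder $\mathcal C_L:=[0,L]\times\sph$, equation \eqref{eq:main} becomes
\begin{equation}\label{eq:neck}
(Q^2-\partial_t^2)v=v^{\crit-1}+\sum_{j\geq1}(\mu e^{-t})^jP_j(\xi)v.
\end{equation}
Here $Q:=(\Delta_{\sph}+\frac{(n-2)^2}4)^{1/2}$ has its spectrum in $\{\frac12,1,\frac32,\dots\}$. The $P_j$ are differential operators of order at most two. Their coefficients are independent of $t$, holomorphic in $\xi$, and bounded by $C^j$ in $C^3(\sph)$.

The space $H^3(\mathcal C_L)$ is an algebra, and the Dirichlet problem for $Q^2-\partial_t^2$ has an inverse from $H^1\times(H^{5/2})^2$ to $H^3$. The constants are independent of $L\geq1$, and the same is true with exponential weights of rate $\frac14$. So there is $\eps_0>0$ such that for complex parameters $|\xi|,|\mu|<\eps_0$ and Dirichlet data $\Vert\varphi\Vert_{H^{5/2}}<\eps_0$, equation \eqref{eq:neck} has a unique solution in a fixed small ball of $H^3(\mathcal C_L)$. We call it the \emph{small solution}. It is holomorphic in $(\varphi,\xi,\mu)$ and satisfies
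\begin{equation}\label{eq:decay}
\Vert v(t,\cdot)\Vert_{H^{5/2}}\leq C\big(e^{-t/4}+e^{-(L-t)/4}\big).
\end{equation}
For $L=4T$, we let $\mathcal N(T)$ send $(\varphi,\xi,\mu)$ to the restrictions of $v$ to the two collars $\{t\leq1\}$ and $\{t\geq L-1\}$. Thus $\mathcal N(T)$ belongs to the Banach space $\mathcal B$ of bounded holomorphic maps from the above ball of parameters to $H^3(\mathcal C_1)^2$.

\begin{prop}\label{prop:neck}
If $\eps_0$ is small enough, then $\mathcal N$ extends to a Dulac map with values in $\mathcal B$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:neck}]
{\it Step 1: extension to a sector.} Let $L_0$ be large. Let $\beta$ increase from $0$ to $1$ on $[1,L_0-1]$, be constant outside this interval, and have derivatives $O(1/L_0)$. The substitution $t=\tilde t+(L-L_0)\beta(\tilde t)$ moves the problem to $\mathcal C_{L_0}$. The new equation is holomorphic in $L$, and its linear part differs from $Q^2-\partial_{\tilde t}^2$ by $O(\eps_0+|L-L_0|/L_0)$. Hence $\mathcal N$ extends holomorphically, with a uniform bound, to discs $|L-L_0|<cL_0$. These extensions agree on the real axis, and the discs cover a sector.

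\medskip\noindent{\it Step 2: expansion to order $D$ for data of size $D^{-C}$.} Let $D\geq8$. In this step, ``bounded'' means bounded by a fixed power of $D$. We set
$$t':=L-t,\quad X:=e^{-t/2},\quad Y:=e^{-t'/2},\quad\kappa:=D-\tfrac14,\quad\varrho:=1000D.$$
For $i\in\{1,3\}$, let $\mathcal X^i$ be the space of families $(v_L)_{L\geq1}$, $v_L\in H^i(\mathcal C_L)$, that are finite sums of terms of the following types, where $a,b$ are nonnegative integers.
\begin{enumerate}
\item[(a)] $X^aY^bP(t,t')$ with $a,b<2D$, where $P$ is a polynomial with values in $H^i(\sph)$. Its degree is at most $2a$ in $t$ and at most $2b$ in $t'$. Its total degree is at most $a+b-1$ if $i=3$, and at most $a+b-2$ if $i=1$. The norm is the supremum of $\Vert P\Vert$ on the complex ball $\{|t|+|t'|\leq\varrho\}$.
\item[(b)] $Y^be^{-\kappa t}P(t')$ with $b<D$, where $P$ is a polynomial of degree at most $2b$ whose coefficients are functions of $(t,\omega)$ in $H^i([0,\infty)\times\sph)$. The norm is the supremum of $\Vert P\Vert$ on $\{|t'|\leq\varrho\}$. We also allow the mirror images of these terms under $t\leftrightarrow t'$.
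\item[(c)] Remainders, with norm $\sup_Le^{DL/4}\Vert v_L\Vert_{H^i}$.
\end{enumerate}
The infimum over all decompositions of the sum of the norms makes $\mathcal X^i$ a Banach space.

A polynomial of degree at most $8D$ grows outside these balls at most by the factor $e^{\delta/100}$, where $\delta$ is the distance to the ball. It follows that $\sup_L\Vert v_L\Vert_{H^i}$ is bounded on the unit ball of $\mathcal X^i$. It also follows that terms with exponents out of range can be reclassified at bounded cost, up to a polynomial factor in the exponents. A term of the form (a) with $a\geq2D$ and $b<D$ is of type (b). A term of the form (a) with $a,b\geq D$, a term of the form (b) with $b\geq D$, and the product of a term (b) by a mirror term are of type (c). The conditions on the degrees are additive. Therefore multiplication is bounded from $\mathcal X^3\times\mathcal X^3$ to both $\mathcal X^3$ and $\mathcal X^1$, and $X^{2j}P_j(\xi)$ maps $\mathcal X^3$ to $\mathcal X^1$ with norm at most $D^CC^j$.

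We claim that the solution operator of the Dirichlet problem for $Q^2-\partial_t^2$ is bounded from $\mathcal X^1\times(H^{5/2})^2$ to $\mathcal X^3$. We first ignore the boundary conditions. Right-hand sides of type (c) are covered by the uniform estimate on $\mathcal C_L$. For type (a), we may assume that $k:=(a-b)/2\geq0$. With $\partial:=\partial_t-\partial_{t'}$, we must invert
\begin{equation}\label{eq:factor}
(Q+k-\partial)(Q-k+\partial)
\end{equation}
on polynomials. By Bernstein's inequality, $\partial$ has norm less than $\frac18$. So a Neumann series inverts each factor without raising degrees, except for the second factor on $\ker(Q-k)$. There we use $P\mapsto\int_0^tP(s,t+t'-s)\,ds$. This map has norm at most $\varrho$ and does not raise the degree in $t'$. It raises the total degree to at most $a+b-1\leq2a$. The result is of type (a) in $\mathcal X^3$.

For type (b), we extend the coefficients to $t\in\rr$. The operator is again \eqref{eq:factor}, now with $k=\kappa-\frac b2$, which is at distance at least $\frac14$ from the spectrum of $Q$. We invert it by the Fourier transform in $t$ and a Neumann series in $\partial_{t'}$.

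It remains to correct the boundary values. Up to remainders, they are sums of terms $e^{-bL/2}c(L)$, where $b<2D$ and $c$ is a polynomial of degree at most $2b$ with values in $H^{5/2}$. The solution of the homogeneous equation with this value at $t=0$ and value $0$ at $t=L$ is
$$(XY)^b\sum_{j\geq0}\big(e^{-(t+2jL)Q}-e^{-(t'+(2j+1)L)Q}\big)c(t+t').$$
On the eigenspaces where $Q<D$, the terms with $j<D$ have the form (a), and the others add up to a remainder. On the space where $Q\geq D$, the term $e^{-tQ}$ has the form (b), and the others add up to a remainder. The claim follows.

By the contraction principle in $\mathcal X^3$, there is $A_1$ such that for $\Vert\varphi\Vert,|\mu|<\eps:=D^{-A_1}$, the small solutions form an element of $\mathcal X^3$ of norm at most $D^C\eps$. This element is holomorphic in $(\varphi,\xi,\mu)$. We can take $A_1$ as large as we wish.

\medskip\noindent{\it Step 3: data of size $\eps_0$.} We set $t_0:=A_2\log D$, with $A_2$ so large that $Ce^{-t_0/4}\leq\eps/8$ in \eqref{eq:decay}. Let $\psi$ be Dirichlet data at $t=t_0$ and $t=L-t_0$ with $\Vert\psi\Vert<\eps$. We solve \eqref{eq:neck} on $[t_0,L-t_0]$ and take the traces $\psi'$ at $2t_0$ and $L-2t_0$. We then solve \eqref{eq:neck} on $[0,2t_0]$ and $[L-2t_0,L]$ with data $\varphi$ and $\psi'$, and we take the traces $\Theta(\psi)$ at $t_0$ and $L-t_0$. By \eqref{eq:decay}, $\Vert\Theta\Vert\leq\eps/4$. By Cauchy's estimate, $\Theta$ is $\frac12$-Lipschitz on the ball of radius $\eps/2$. Its fixed point is given by the small solution on $\mathcal C_L$.

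Step 2 applies to the middle cylinder, and gives for each component of $\psi'$
$$\psi'=\sum_{b<D/4}e^{-b(L-3t_0)/2}c_b(L-3t_0)+O\big(e^{-D(L-3t_0)/16}\big),\qquad\deg c_b\leq2b.$$
The $c_b$ are determined by the asymptotics as $L\to\infty$. So they are bounded linear functions of the element of $\mathcal X^3$, and they are holomorphic in the parameters. Since $L=4T$, the sum is a polynomial in $x=e^{-T}$ and $w=Te^{-T}$. If $A_1$ and then $A$ are large, its norm is at most $\eps_0/4$ on $\{|x|,|w|<D^{-A}\}$. The first end piece does not depend on $L$, and the second depends on $L$ only through its parameter $\mu e^{2t_0}x^4$.

We now drop the error term in $\psi'$ and regard $x,w$ as independent variables. The modified map $\Theta$ is still a contraction, so its fixed point is holomorphic in $(x,w,\varphi,\xi,\mu)$. Restricting the end pieces to the collars defines a uniformly bounded holomorphic map of $(x,w)$ with values in $\mathcal B$. It differs from $\mathcal N(T)$ by $O((D^Ae^{-T})^{D/4})$. Replacing $D$ by $4D$ and increasing $A$ gives \eqref{def:dulac}.
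\end{proof}

\section{Reduction of the problem to the zeros of Dulac germs}\label{sec:reduc}

We prove Theorem \ref{th:main}, assuming Theorem \ref{th:fin}. Near any solution, the solution set is an analytic subset of a finite-dimensional analytic manifold. The action functional of \eqref{eq:main} is constant along arcs of critical points, where it equals $\En/n$. Hence $\En$ is constant on each component of the solution set. It is therefore enough to show that any sequence $u_k\in\mathcal S_\Lambda$ has infinitely many terms in one component. We pass to subsequences freely.

\subsection{Decomposition into thick pieces and necks}

The sequence is bounded in $H^1(M)$. By Struwe's theorem \cite{Struwe} (see \cite{Vetois} for manifolds), $u_k$ is the sum of its weak limit, of a term that tends to $0$ in $H^1(M)$, and of finitely many solutions to \eqref{eq:rn} rescaled at centers $x_k^i$ and scales $\delta_k^i\to0$.

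We group the bubbles according to the limits of their centers, and fix a chart as in Section \ref{sec:neck} at each limit. For each group, let $\xi_k$ be one of its centers, and let $r_k$ be the diameter of its set of centers plus its largest scale. We attach to the group the neck $\chi_{\xi_k,1}(\{r_k/\rho\leq|y|\leq\rho\})$, where $\rho>0$ is small and fixed. We rescale the region inside the neck to the unit ball. In that ball, we repeat the construction with those bubbles of the group for which $\delta_k^i=o(r_k)$. Each new group is strictly smaller than the previous one, because either a bubble has been discarded or two rescaled centers have distinct limits. So the process stops.

We obtain finitely many necks $e=1,\dots,m$, with parameters $(\xi_e,\mu_e)$ and lengths $4T_e\to\infty$. The components of their complement are the \emph{thick pieces}. One of them is $M$ minus some small balls. Each of the others converges, after rescaling, to the unit ball minus some disjoint balls.

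By Struwe's decomposition, the functions $|u_k|^{\crit}$ are equi-integrable after rescaling near each thick piece. For $\rho$ small, their integral near each neck is as small as we wish. We now use the standard $\eps$-regularity estimate: a small $L^{\crit}$ norm on a ball controls all derivatives on a smaller ball. It shows that the rescaled $u_k$ converge smoothly near the thick pieces, and that the functions $v$ in \eqref{def:chart} are uniformly small in $C^3$ on the necks. Absorbing $v^{\crit-1}$ in the linear estimate, we see that these functions are the small solutions of Section \ref{sec:neck}. We may assume that their data and parameters have norm at most $\eps_0/2$.

\subsection{The finite-dimensional system}

Let $\zeta_e$ be the center of the neck $e$ in the rescaled coordinates of the thick piece that surrounds it. Along our sequence, $\zeta\to\zeta^*$. We now treat $(T,\zeta)$ as free parameters. If the neck $e$ lies directly inside the neck $e'$, then
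$$\xi_e=\xi_{e'}+\mu_{e'}e^{-4T_{e'}}g(\xi_{e'})^{-1/2}\zeta_e,\qquad\mu_e=\rho_e\,\mu_{e'}e^{-4T_{e'}},$$
with $\rho_e$ constant. Thus all the $(\xi_e,\mu_e)$ are analytic in $\zeta$ and $x:=(e^{-T_e})_e$.

Let $\Sigma$ be the disjoint union of the limiting thick pieces, and let $\Sigma^+$ be $\Sigma$ together with the two collars of each neck. We identify $\Sigma^+$ with the corresponding set for the parameters $(T,\zeta)$. For this we use the identity away from the holes, the affine map that matches the neck coordinates near each hole, and fixed cutoff functions in between. Since $g$ and $h$ are analytic, \eqref{eq:main} becomes $\mathcal P_{\zeta,x}U=U^{\crit-1}$ on $\Sigma^+$, where the elliptic operator $\mathcal P_{\zeta,x}:H^3\to H^1$ is holomorphic in $(\zeta,x)$.

For $U\in H^3(\Sigma^+)$, let $U_e$ be its restriction to the collars of $e$ and let $\varphi_e(U)$ be its trace at the two ends of $e$, both written in cylindrical variables. For $N_e\in\mathcal B$, we define
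$$\mathcal F(U,\zeta,x,N):=\Big(\mathcal P_{\zeta,x}U-U^{\crit-1},\ \big(U_e-N_e(\varphi_e(U),\xi_e,\mu_e)\big)_e\Big).$$
This is a holomorphic map with values in a Hilbert space. A real zero of $\mathcal F$ with $x_e=e^{-T_e}$ and $N_e=\mathcal N(T_e)$ can be glued to the small solutions on the necks. This gives a solution to \eqref{eq:main} that depends continuously on the zero. Each $u_k$ arises in this way, and the corresponding zeros converge to a zero $(U^*,\zeta^*,0,\mathcal N(\infty))$.

Let $\mathcal L$ be the derivative of $\mathcal F$ with respect to $U$ at this point. Interior estimates bound the $H^3$ norm of $V$ near $\Sigma$, and hence its traces, by $\Vert\mathcal LV\Vert+\Vert V\Vert_{L^2}$. The second component of $\mathcal LV$ then controls $V$ on the collars. Therefore
$$\Vert V\Vert_{H^3(\Sigma^+)}\leq C\big(\Vert\mathcal LV\Vert+\Vert V\Vert_{L^2(\Sigma^+)}\big),$$
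so $\mathcal L$ has finite-dimensional kernel and closed range.

We solve the projection of the equation $\mathcal F=0$ onto the range by the implicit function theorem. This expresses $U$ as a holomorphic function of $(z,x,N)$, where $z$ consists of $\zeta-\zeta^*$ and of the projection of $U-U^*$ onto the kernel. The remaining equations are the scalar products of $\mathcal F$ with a real basis of the orthogonal complement of the range. We substitute $x_e=e^{-T_e}$ and $N_e=\mathcal N(T_e)$. By Proposition \ref{prop:neck}, these equations become Dulac germs with a common domain.

Their zero set $Z$ is mapped continuously into the solution set of \eqref{eq:main}, and the $u_k$ are the images of points that tend to the base point. By Theorem \ref{th:fin}, infinitely many $u_k$ lie in one component. Theorem \ref{th:main} follows.

\section{Finiteness for Dulac germs}\label{sec:fin}

In this section we prove Theorem \ref{th:fin}.

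\subsection{Scales and systems}

We fix a nonprincipal ultrafilter on $\mathbb N$. A property holds for \emph{most} $k$ if it holds on a set of the ultrafilter. Limits and inequalities between sequences are understood in this sense, and we often omit the index $k$. We set $\nu:=m+N$ and $\tau:=T_1+\dots+T_m$.

Let $a$ be a sequence tending to the base point. A \emph{scale} for $a$ is a sequence $\sigma\in(0,\frac12]$ with $\tau(a)=O(|\log\sigma|)$. A sequence is \emph{flat} if its modulus is at most $\sigma^q$ for every $q$. A germ $F$ is flat if $F(a)$ is. We set $\sigma_0:=e^{-\tau(a)}$ if $m\geq1$, and $\sigma_0:=\frac12$ if $m=0$. A scale either defines the same flat sequences as $\sigma_0$, or satisfies $\log\sigma_0=o(\log\sigma)$. In the latter case we call it \emph{fine}.

A \emph{system} of length $r$ is a tuple $G=(G_1,\dots,G_r)$ of flat germs, together with an $r\times r$ minor $J$ of its Jacobian matrix that is not flat. We set $Y_G:=\{G=0,\ J\neq0\}$. Newton's method gives $a^G\in Y_G$, at flat distance from $a$, which differs from $a$ only in the $r$ coordinates of the minor. The other coordinates are local coordinates on the level sets of $G$, and we call the corresponding derivatives \emph{tangential}. Let $r(a,\sigma)$ be the maximal length of a system. If $G$ has this length, we call it \emph{maximal}. All tangential derivatives of a flat germ are then flat, since otherwise $G$ could be lengthened.

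\begin{prop}\label{prop:CV}
For every scale $\sigma$, the following properties hold.
\begin{enumerate}
\item[(C)] For every system $G$ and every small box $B$, one component of $Y_G\cap B$ contains $a_k^G$ for most $k$.
\item[(V)] There is a maximal system $G$ such that, given a family of flat germs with a common domain, for most $k$ all its members vanish at $a_k^G$.
\end{enumerate}
\end{prop}

\noindent Applying (V) to the numerators of all tangential derivatives, we see that a flat germ that is analytic on $B$ vanishes on the whole component given by (C).

\begin{proof}[Proof of Theorem \ref{th:fin}]
The set $Z$ is locally connected. So we can choose a scale with $\sigma_k$ smaller than the distance from $a_k$ to the other components of $Z$. The germs defining $Z$ are flat. Hence they vanish on a connected set that contains $a_k^G$ for most $k$. Since $|a_k^G-a_k|<\sigma_k$, the points $a_k$ and $a_k^G$ lie in the same component of $Z$.
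\end{proof}

\noindent We prove Proposition \ref{prop:CV} by induction on $m$, through five claims. We assume that all the results of this section hold with fewer than $m$ long variables and any $N$. If $m=0$ and $\sigma=\sigma_0$, a germ is flat exactly when it vanishes at $0$. Then (C) is the implicit function theorem, and (V) holds with $G=z$. We leave this case aside.

\subsection{Formal expansions}

We first choose coordinates $p$. If $\sigma$ is fine, we take $p=(T,z)$ and $l=0$.

If $\sigma=e^{-\tau}$, we call $T_i$ \emph{leading} when $\lambda_i:=\lim T_i/\tau>0$. The $\mathbb Q$-span of these $\lambda_i$ has a basis $\beta_1,\dots,\beta_l>0$ such that $\lambda_i=n_i\cdot\beta$ with $n_i\in\mathbb N^l$. To find it, enclose the $\lambda_i$ in a rational simplicial cone of positive elements and clear denominators. We choose rational linear forms $t_j$ in the leading variables such that $t_j/\tau\to\beta_j$. We also choose a basis $t'$ of the group generated by the forms $T_i-n_i\cdot t$. Then $(t,t')$ is a linear change of the leading variables, and $t'=o(\tau)$. Up to a sign or a translation, each component of $t'$ tends to $+\infty$ or to $0$. We let $p$ consist of the $1/t_j$, of $t'$, of the nonleading $T_i$ and of $z$. The coordinates that tend to $+\infty$ are the long variables of $p$. There are at most $m-l<m$ of them, and $\sigma$ is a fine scale for $p(a)$.

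\medskip\noindent We say that $(a,\sigma)$ is \emph{prepared} if there are a scale $\sigma'$ for $p(a)$ with $\log\sigma'=o(\log\sigma)$, and a system $G'$ as in (V) for $(p(a),\sigma')$, such that
\begin{equation}\label{eq:prep}
|p(a)-b|\leq\sigma^c\ \hbox{ for some }c>0,\qquad\hbox{where }b:=p(a)^{G'}.
\end{equation}
Assume that this holds, and let $d$ be the length of $G'$. We write
$$y:=p(a)-b\in\rr^d,\qquad x_j:=e^{-t_j(b)},\qquad u:=(x,y).$$
We use the same letters for the corresponding variables. Let $K$ be the fraction field of the ring of Dulac germs in $p$ modulo the $\sigma'$-flat germs. By (V), its elements can be evaluated at $b$, and its nonzero elements have size $\sigma^{o(1)}$ there. The tangential derivatives for $G'$ induce derivations $\delta_1,\dots,\delta_{\nu-d}$ of $K$.

Let $F$ be as in \eqref{def:germ}. In $F(b+y)$, we replace $E$ by $E_D$ in each leading variable, and we write $e^{-T_i}=x^{n_i}e^{n_i\cdot t(b)-T_i(b+y)}$. This gives a function $F_D(x,y)$. Its Taylor coefficients of degree less than $D$ do not depend on $D$. They are real, by uniqueness of asymptotic expansions. As functions of $b$, they are Dulac germs with a common domain, divided by monomials in the $1/t_j$ and $e^{-t'}$. So they define a series
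$$\hat F\in\mathcal R:=K[[x,y]].$$
Fix a small $\theta>0$ and let $D\leq\sigma^{-\theta/(2A)}$. By \eqref{def:dulac}, $F_D$ is holomorphic on the polydisc of radius $\sigma^\theta$, and
\begin{equation}\label{eq:FD}
|F_D|\leq C\ \hbox{ on this polydisc},\qquad|F(a)-F_D(u)|\leq C\sigma^{\theta D}.
\end{equation}
If $\sigma$ is fine, $F_D$ is simply $F(b+\cdot)$ and $\hat F$ is its Taylor series.

The sequences bounded by a power of $1/\sigma$, modulo the flat sequences, form a field with valuation $\lim\log|\cdot|/\log\sigma$. This valuation is trivial on $K$. We embed the field in a Hahn field $\mathbf k((\mathbf t^\rr))$ with $K\subset\mathbf k$. The components of $u$ have positive valuation, so series in $\mathcal R$ can be evaluated at $u$. By \eqref{eq:FD}, $\hat F(u)=F(a)$ in the Hahn field. We let $I$ be the prime ideal of series that vanish at $u$. Thus $F$ is flat if and only if $\hat F\in I$.

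\begin{claim}\label{cl:rank}
Let $(a,\sigma)$ be prepared.
\begin{enumerate}
\item[(i)] The matrix $(\partial_yf)_{f\in I}$ has rank $\hbox{\rm ht}\,I$ modulo $I$. Every system has a nonflat minor in the variables $y$. In particular $r(a,\sigma)\leq\hbox{\rm ht}\,I\leq d$.
\item[(ii)] If $\sigma=e^{-\tau}$, then $d<\nu$, and for every system $G$, the Jacobian matrix of $(G,\tau)$ has a nonflat minor of order $r+1$. This remains true if a linear function of $z$ is added to $\tau$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:rank}]
The valuations $\beta_j$ of the $x_j$ are rationally independent. We choose $\mathbb Q$-linear maps $\gamma_i:\rr\to\mathbb Q$ such that $(\gamma_i(\beta_j))$ is the identity matrix. The formula $\mathcal D_i\mathbf t^\beta=\gamma_i(\beta)\mathbf t^\beta$ defines $\mathbf k$-linear derivations that do not decrease the valuation. The matrix $(\mathcal D_ix_j/x_j)$ is the identity up to terms of positive valuation. Applying the $\mathcal D_i$ to $f(u)=0$ expresses $\partial_xf(u)$ linearly in terms of $\partial_yf(u)$, with coefficients independent of $f\in I$. Nagata's criterion now gives the first assertion.

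We extend $\delta_j$ to $\mathbf k$, and then coefficientwise to the Hahn field. After adding a combination of the $\mathcal D_i$, we get a derivation $\mathcal D$ that extends $\delta_j$, does not decrease the valuation, and satisfies $\mathcal Dx_i=-x_i\delta_jt_i$. Let $F$ be flat. Applying $\mathcal D$ to $\hat F(u)=0$ gives, by the chain rule,
$$dF(a)\cdot(\delta_jb+\mathcal Dy)=0.$$
The tangential components of these $\nu-d$ vectors form the standard basis. So a combination of differentials of flat germs vanishes as soon as its $y$-components do. This proves (i).

In case (ii), $\tau$ defines an element of $K$. Suppose that all the $\delta_j\tau$ vanish, which includes the case $d=\nu$. By the induction hypothesis, $\tau$ is then constant on a connected manifold containing most $b_k$. This is impossible since $\tau(b)\to\infty$. So $\delta_j\tau\neq0$ for some $j$. As $\mathcal Dy$ has positive valuation, $d\tau(a)\cdot(\delta_jb+\mathcal Dy)\neq0$. This proves (ii).
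\end{proof}

\begin{claim}\label{cl:gap}
Let $(a,\sigma)$ be prepared and let $G$ be a system with $G(a)=0$. Assume that the germ $F$ and all its tangential derivatives are flat. Then $|F(a)|\leq\exp(-\sigma^{-\theta'})$ for some $\theta'>0$. If $\sigma$ is fine, then $F(a)=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:gap}]
By Claim \ref{cl:rank}, the ring $\mathcal R_I/(\hat G)$ is regular. Let $\mathfrak n$ be its maximal ideal. The vector fields in the directions $y$ that annihilate $G$ act on this ring, and they span the dual of $\mathfrak n/\mathfrak n^2$. In characteristic zero, an element of $\mathfrak n^q\setminus\mathfrak n^{q+1}$ therefore has a derivative of order $q$ outside $\mathfrak n$. Hence $\hat F$ lies in $\bigcap_q\mathfrak n^q=0$. This means that
\begin{equation}\label{eq:formal}
H\hat F=\sum_iH_i\hat G_i\qquad\hbox{with }H,H_i\in\mathcal R\hbox{ and }H\notin I.
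\end{equation}
We make this identity quantitative by Hironaka's division algorithm.

We give the variables $u_i$ rationally independent weights in $(2,3)$, and write $\langle\alpha\rangle$ for the weight of $u^\alpha$. The order of a series is the least weight of its monomials. Let $F_1,\dots,F_s$ be germs and $I_0:=(\hat F_1,\dots,\hat F_s)$. We call a series \emph{admissible} if it is a combination of the $\hat F_i$ with coefficients in $K[u]$. By Dickson's lemma, finitely many series $S_j=u^{\alpha_j}+R_j\in I_0$, with $R_j$ of order greater than $\langle\alpha_j\rangle$, have initial monomials that generate all the initial monomials of $I_0$. Truncating their cofactors, we may take the $S_j$ admissible.

The coefficients of finitely many admissible series lie in a ring generated by germs with a common domain and by finitely many inverses. By (V), for most $k$, evaluation at $b_k$ is a homomorphism on the image of this whole ring in $K$. We fix $\theta$ so small that $|u^\alpha|\leq\sigma^{2\theta\langle\alpha\rangle}$. We take $D:=\lfloor\sigma^{-\theta/(2A)}\rfloor$, or $D:=\infty$ if $\sigma$ is fine, and we set
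$$\Vert f\Vert:=\sum_{\langle\alpha\rangle<D}|f_\alpha(b)|\,\sigma^{\theta\langle\alpha\rangle},\qquad[f]:=\sum_{\langle\alpha\rangle<D}f_\alpha(b)u^\alpha.$$
This seminorm is submultiplicative. By \eqref{eq:FD} and the choice of $\theta$,
\begin{equation}\label{eq:eval}
|[\hat F_i]-F_i(a)|\leq C\sigma^{\theta D},\qquad|[ff']-[f][f']|\leq\sigma^{\theta D}\Vert f\Vert\Vert f'\Vert.
\end{equation}
An admissible series $W$ of order at least $q$ satisfies $\Vert W\Vert\leq\sigma^{\theta q-o(1)}$. Indeed, its finitely many coefficients of weight less than $2q$ are at most $\sigma^{-o(1)}$, and the others are at most $\sigma^{-\theta\langle\alpha\rangle/2-o(1)}$ by \eqref{eq:FD} and Cauchy's estimate. In particular $\Vert R_j\Vert\leq\frac12\sigma^{\theta\langle\alpha_j\rangle}$.

To divide $W$, we write $W=\sum_jU_j^0u^{\alpha_j}+W^0$, assigning each monomial to the first $u^{\alpha_j}$ that divides it, if there is one. We then repeat the operation with $-\sum_jU_j^0R_j$. Each step increases the order by a fixed amount and at least halves the seminorm. The final remainder lies in $I_0$ and has no monomial divisible by any $u^{\alpha_j}$, so it is zero. Hence, modulo terms of weight at least $D$,
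\begin{equation}\label{eq:div}
W=\sum_jU_jS_j\qquad\hbox{with}\qquad\sum_j\sigma^{\theta\langle\alpha_j\rangle}\Vert U_j\Vert\leq2\Vert W\Vert.
\end{equation}
With \eqref{eq:eval}, we get $|[W]|\leq\sigma^{\theta q-C}(\sum_i|F_i(a)|+\sigma^{\theta D})$, where $C$ is independent of $q$.

We apply this to the germs $F,G_1,\dots,G_r$ and to $W:=H^q\hat F-\sum_iH_i^q\hat G_i$, where the superscript denotes truncation at weight $q$. By \eqref{eq:formal}, $W$ has order at least $q$. Since $G(a)=0$, we obtain
$$|H^q(u)F(a)|\leq\sigma^{\theta q-C}|F(a)|+\sigma^{\theta D-C}.$$
As $H\notin I$, we have $|H^q(u)|\geq\sigma^{C'}$ with $C'$ independent of large $q$. Fixing $q$ large proves the claim.
\end{proof}

\begin{claim}\label{cl:fine}
Assume that {\rm(V)} holds for $(a,\sigma_0)$, and let $\sigma$ be fine. Then $(a,\sigma)$ is prepared, with either $\sigma'=\sigma_0$ or $d<r(a,\sigma_0)$. Moreover, {\rm(V)} holds for $(a,\sigma)$.
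\end{claim}

\begin{proof}[Proof of Claim \ref{cl:fine}]
Suppose first that $(a,\sigma)$ is prepared. We choose a maximal system $G$ whose minor is in the variables $y$. We replace $a$ by $a^G$, which does not change $b$. Given a family of flat germs with a common domain, we choose members $F_1,\dots,F_s$ whose series generate the same ideal $I_0$ as the whole family. By Claim \ref{cl:gap}, $F_i(a)=0$.

For $k$ in one set of the ultrafilter, the following facts hold for all members $F$ at once: $\Vert\hat F\Vert$ is finite, the $R_j$ satisfy the above bounds, and evaluation at $b_k$ is a homomorphism on the ring generated by all the coefficients involved. For these $k$, \eqref{eq:div} holds with $W=\hat F$ and $D=\infty$, so $F(a_k)=0$. This proves (V).

In general, we start with $\sigma'=\sigma_0$. If \eqref{eq:prep} fails, we set $\sigma'':=|a-b|$. Then $\log\sigma'=o(\log\sigma'')$ and $\log\sigma''=o(\log\sigma)$. The pair $(a,\sigma'')$ is prepared, so it satisfies (V). Some $y_j$ is not $\sigma''$-flat, so the corresponding ideal $I$ is not maximal, and $r(a,\sigma'')<d$ by Claim \ref{cl:rank}. We replace $\sigma'$ by $\sigma''$ and repeat. Since $d$ decreases, \eqref{eq:prep} holds after finitely many steps.
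\end{proof}

\noindent Applying Claim \ref{cl:fine} to $p(a)$, which has fewer long variables, we find that $(a,e^{-\tau})$ is always prepared. Therefore Claims \ref{cl:rank} and \ref{cl:gap} apply, at the scale $e^{-\tau}$, to every sequence in the closure of a small box along which $\tau\to\infty$, whatever its limit.

\subsection{Curves}

We say that a function \emph{keeps its size} on a sequence of discs if its modulus stays within a bounded factor of its modulus at the center.

\begin{claim}\label{cl:curve}
Let $m\geq1$ and $\sigma=e^{-\tau}$. Let $G$ be a system of length $\nu-1$ with $G(a)=0$.
\begin{enumerate}
\item[(i)] Most $a_k$ lie on an analytic arc $\Gamma\subset Y_G$, parametrized by $\tau\in[\tau_0,\infty)$, that tends to the base point.
\item[(ii)] Let $c$ be a sequence on $\Gamma$ with $\tau(c)\to\infty$, and let $\rho>0$. The parametrization extends holomorphically to the discs $|\tau-\tau(c)|<\rho$. On these discs, $T-T(c)$ is bounded, $z=o(1)$, and every germ that is not flat at $c$ keeps its size.
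\item[(iii)] Near the end of $\Gamma$, the germs that are flat at $a$ vanish identically, and the other germs have no zero.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:curve}]
(i) For a small box $B$, we set
$$\psi_B:=\prod_i(e^{-R}-e^{-T_i})\prod_j(r^2-z_j^2).$$
We fix an integer $q$ with $|J(a)|\geq2\sigma^q$, and let $\mathcal K:=\overline B\cap\{G=0,\ |J|\geq e^{-q\tau}\}$. By Claim \ref{cl:rank}, along every sequence in $\mathcal K$ with $\tau\to\infty$, the system $G$ is maximal and $\tau$ is a local coordinate on $Y_G$. By Claim \ref{cl:gap}, a germ that is flat along such a sequence is at most $\exp(-e^{\theta\tau})$ along it, for some $\theta>0$. Consequently, for every germ $F$ for which $B$ is small,
\begin{equation}\label{eq:barrier}
|F|\neq e^{-\tau^2}\ \hbox{ at all points of }\mathcal K\hbox{ where }\tau\hbox{ is large}.
\end{equation}
We apply this to $F=(J^2-e^{-2q\tau})\psi_B$, which is not flat at $a$. For $\tau_0$ large, this function stays positive on the component of $a_k$ in $\mathcal K\cap\{\tau\geq\tau_0\}$. On this component, $\tau$ is then a proper local diffeomorphism to $[\tau_0,\infty)$, hence a diffeomorphism. There are finitely many such arcs, since $\mathcal K\cap\{\tau=\tau_0\}$ is compact and discrete. One of them, $\Gamma$, contains most $a_k$. Applying \eqref{eq:barrier} to $\psi_{B'}$ for smaller boxes $B'$ shows that $\Gamma$ tends to the base point. In particular, \eqref{eq:barrier} holds on $\Gamma$ for every germ.

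\medskip\noindent(ii) We prepare $(c,e^{-\tau})$. Claim \ref{cl:rank} gives $d=\nu-1$, so $b$ lies on an arc. Indeed, if $p$ has long variables, then $\sigma'$ is the scale $\sigma_0$ of $p(c)$, by Claims \ref{cl:rank} and \ref{cl:fine}. The induction hypothesis gives the arc, and we let $\eta$ be the sum of the long variables of $p$. If $p$ has no long variable, then $b$ lies on an analytic half-branch, whose parameter we write $e^{-\eta}$.

In both cases $\eta(b)=o(\tau(c))$, and $K$ lies in a field of germs of functions of $\eta$ that is stable under differentiation. The nonzero elements of this field have constant sign for large $\eta$, and keep their size on the discs $|\eta-\eta(b)|<1$. Thus every element is eventually monotone, and l'H\^opital's rule gives
$$\frac{dt_1}{d\eta}\to\infty,\qquad\frac{dt_j}{dt_1}\to\frac{\beta_j}{\beta_1}.$$
We parametrize the complexified arc as $b(\zeta)$, where $\zeta:=\beta_1^{-1}\frac{dt_1}{d\eta}(b)\,(\eta-\eta(b))$ and $|\zeta|<2\rho$. On this disc $\eta-\eta(b)=o(1)$. By Cauchy's estimate, every element of $K$ changes there by a factor $1+o(1)$. It follows that
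$$t_j(b(\zeta))=t_j(b)+\beta_j\zeta+o(1),\qquad\tau(b(\zeta))=\tau(c)+\zeta+o(1).$$
We set $x_j(\zeta):=e^{-t_j(b(\zeta))}$. The $\beta_j$ are rationally independent, so a nonzero element of $K[x]$ has one dominant monomial. Hence it keeps its size on the disc.

Let $G^q\in K[x,y]^d$ be the truncation of $\hat G$ at a large degree $q$, and let $J^q:=\det\partial_yG^q$. By Claim \ref{cl:rank}, $|J^q(u)|\geq\sigma^C$ with $C$ independent of $q$. Newton's method gives a zero $y^q$ of $G^q(x,\cdot)$ at $\zeta=0$. For $q$ large, its distance to $y$ is less than any prescribed power of $\sigma$. We continue this zero analytically in $\zeta$.

The algebra $K(x)[y,1/J^q]/(G^q)$ is finite-dimensional over $K(x)$. So for each $H\in K[x,y]$, there is a nontrivial relation $\sum_ir_iH^i=0$, with $r_i\in K[x]$, that holds wherever $G^q=0$ and $J^q\neq0$. The modulus of a nonzero root of this polynomial is within a bounded factor of one of the finitely many numbers $|r_i/r_j|^{1/(j-i)}$ with $r_i,r_j\neq0$. These numbers keep their size. By continuity, $H$ keeps its size as long as the continuation exists. We apply this to the $y_j$ and to $J^q$. The zero remains small and nondegenerate, so it extends to a holomorphic function $y^q(\zeta)$ on the whole disc.

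The expansions of Dulac maps hold in half-strips. Hence, near $y^q(\zeta)$, the difference $G-G^q$ and its $y$-derivatives are less than any prescribed power of $\sigma$ when $q$ is large. Newton's method then gives a holomorphic solution $y(\zeta)$ of $G(b(\zeta)+y)=0$, equally close to $y^q(\zeta)$. By uniqueness, it passes through $c$ at $\zeta=0$. Along it, $\tau=\tau(c)+\zeta+o(1)$, so we can use $\tau$ as the parameter on the disc of radius $\rho$. Finally, a nonflat germ keeps its size because its truncation does.

\medskip\noindent(iii) If $F$ is not flat at $a$, it has no zero for large $\tau$, by \eqref{eq:barrier}. If $F$ is flat at $a$, then Claim \ref{cl:gap} and \eqref{eq:barrier} give $|F|<e^{-\tau^2}$ near the end of $\Gamma$. There is then a single $\theta>0$ such that $|F|\leq\exp(-e^{\theta\tau})$ for all large $\tau$, since otherwise a diagonal sequence would contradict Claim \ref{cl:gap}. Since (ii) holds for every sequence, $F|_\Gamma$ extends to a bounded holomorphic function on a half-strip of any given width. By the Phragm\'en--Lindel\"of principle, it vanishes.
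\end{proof}

\subsection{From curves to arbitrary systems}

Let $G$ be a system of length $r$ and let $B$ be a small box. We set
$$\phi:=J^2\psi_Be^{-\tau},\qquad\pi:=(e^{-T_1},\dots,e^{-T_m},z).$$
We will apply Lemma \ref{lem:max} to $f_k=\log\phi$ and to one of the following compact sets:
\begin{align*}
\Sigma_k&:=\hbox{the component of }a_k^G\hbox{ in }Y_G\cap B\cap\{\phi\geq e^{-3}\phi(a_k^G)\},\\
\Sigma_k'&:=\hbox{the component of }a_k^G\hbox{ in }\Sigma_k\cap\{\tau=\tau(a_k^G)\}.
\end{align*}
The resulting points $c$ satisfy $\phi(c)\geq e^{-2}\phi(a^G)$, so they are interior maxima.

Consider a scale for $c$ at which $\phi(c)$ is not flat. By Cramer's rule, there are vector fields $X_j$ with germ coefficients that annihilate $G$ and are independent modulo flat sequences. In the case of $\Sigma_k$ we take $\nu-r$ of them. In the case of $\Sigma_k'$, at the scale $e^{-\tau}$, we take $\nu-r-1$ of them that also annihilate $\tau$, using Claim \ref{cl:rank}. The germs $\phi X_j(\log\phi+\ell\cdot\pi)$ vanish at $c$. By \eqref{eq:max}, the determinant of the matrix $X_iX_j(\log\phi+\ell\cdot\pi)(c)$ is not flat. Adjoining these germs to $G$, we obtain
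\begin{equation}\label{eq:ext}
\hbox{a system vanishing at }c,\hbox{ of length }\nu\hbox{ for }\Sigma_k\hbox{ and }\nu-1\hbox{ for }\Sigma_k'.
\end{equation}

\begin{claim}\label{cl:exp}
Properties {\rm(C)} and {\rm(V)} hold when $m\geq1$ and $\sigma=e^{-\tau}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:exp}]
We may assume that $a=a^G$. Let $F$ be a germ that is flat together with all its tangential derivatives, and let $B$ be small for $F$ and $G$. On $\Sigma_k'$ we have $|J|\geq\sigma^C$. So there is $q$ such that near each $c\in\Sigma_k'$, the set $Y_G$ is a holomorphic graph over a ball of radius $\sigma^{q-1}$. Let $\Omega(c)$ be the maximum of $|F|$ on the graph over the real ball of radius $\sigma^q$. This is a continuous function of $c$.

By Taylor's formula and Cauchy's estimates, $\Omega$ is flat along a sequence $c$ if and only if $F$ and all its tangential derivatives are flat at $c$. They are then flat at the point where the maximum is attained, and Claim \ref{cl:gap} gives $\Omega(c)\leq\exp(-e^{\theta\tau})$. This applies to $c=a$. It also shows that for most $k$, $\Omega$ does not take the value $e^{-\tau^2}$ on $\Sigma_k'$. As $\Sigma_k'$ is connected, for most $k$ we have
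\begin{equation}\label{eq:slice}
\Omega<e^{-\tau^2}\quad\hbox{and}\quad\phi\geq e^{-C\tau}\quad\hbox{on }\Sigma_k'.
\end{equation}

Take any subsequence of such indices along which $\tau(a_k)\to\infty$. We extract further by Lemma \ref{lem:max} and relabel. By \eqref{eq:ext} and Claim \ref{cl:curve}, infinitely many of the points $c_k\in\Sigma_k'$ lie on one arc, on which $G=0$ and $\phi>0$. So the corresponding $a_k$ lie in one component of $Y_G\cap B$. By \eqref{eq:slice} and Claim \ref{cl:curve}, $F$ and all its tangential derivatives vanish on the arc. Hence $F$ vanishes on that component.

If (C) failed, we could take $F=0$ and start from a subsequence whose points lie in distinct components, which is a contradiction. So (C) holds. Starting from a subsequence inside the component given by (C), we see that $F$ vanishes on this component. If $G$ is maximal, this applies to every flat germ. By analytic continuation, all the members of a family with a common domain vanish on the component given by (C) in one fixed box. This proves (V).
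\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:CV}]
By Claims \ref{cl:fine} and \ref{cl:exp}, only (C) at fine scales remains. These claims and Claim \ref{cl:rank} also show that, at any scale, there is no system of length $\nu$ unless there is no long variable and $z$ is flat.

Suppose that (C) fails. Along a subsequence, the sets $\Sigma_k$ lie in distinct components of $Y_G\cap B$. Let $c_k\in\Sigma_k$ be given by Lemma \ref{lem:max}. For $\eps>0$, the set $\{\phi\geq\eps\}$ is compact in the manifold $Y_G\cap B$, so it meets finitely many components. Hence $\phi(c)\to0$. Since $\phi\leq Ce^{-\tau}$, the sequence $\phi(c)$ is a scale for $c$. By \eqref{eq:ext}, there is a system of length $\nu$ at this scale. Therefore $c$ has a finite limit $c_\infty$, and $c-c_\infty$ is flat. As $\phi(c_\infty)=0$, the sequence $\phi(c)$ is flat at the scale $\phi(c)$. This is absurd, and the induction is complete.
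\end{proof}

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:rn}]
Stereographic projection identifies the solutions to \eqref{eq:rn} with the solutions to \eqref{eq:main} on the round sphere with $h\equiv n(n-2)/4$, and it preserves $\En$. So Theorem \ref{th:main} applies. Sign-changing solutions exist by \cite{Ding}. The set of their energies is nonempty and has finitely many elements below any bound, so it has a least element.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:blow}]
The energy takes finitely many values on $\mathcal S_{\Lambda+1}$, so $\En(u_k)=\Lambda$ for large $k$. The union of the compact components of $\mathcal S_\Lambda$ is compact, so it contains only finitely many $u_k$. A nondegenerate solution is isolated, and hence forms a compact component by itself.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
Consider the map $(h,u)\mapsto\Delta_gu+hu-u^{\crit-1}$ from $\mathcal H\times(H^3(M)\setminus\{0\})$ to $H^1(M)$. It is smooth, and Fredholm of index zero in $u$. At one of its zeros, a linear form that annihilates the range of the differential is given by a solution $\varphi$ of the linearized equation such that $\int_M\tilde hu\varphi\,dv_g=0$ for all $\tilde h\in\mathcal H$. By density, $u\varphi=0$. Since $u$ is analytic and not identically zero, $\varphi=0$. So $0$ is a regular value.

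By the Sard--Smale theorem, for $h$ in a residual set, all nonzero solutions are nondegenerate and hence isolated. Every component of $\mathcal S_\Lambda$ is then a point, and Theorem \ref{th:main} shows that $\mathcal S_\Lambda$ is finite.
\end{proof}

\end{document}
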